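\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\R^N}
\newcommand{\mbS}{\mathbb{S}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Sc}{S_{\textup{curl}}}
\newcommand{\eps}{\varepsilon}

\title{Symmetry breaking and uniqueness of ground states to the critical curl-curl equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

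\begin{document}
\maketitle

\begin{abstract}
This paper is concerned with the ground state solutions to
\[
\nabla\times\nabla\times\UU=|\UU|^{2^*-2}\UU,\qquad \UU\colon\rn\to\rn,
\]
that is, with the optimizers of the Sobolev inequality for the curl operator. No symmetry is assumed. We prove that, for every $N\ge5$, no ground state has the cylindrical form commonly used to construct solutions. For all sufficiently large $N$ we classify the ground states: there is exactly one up to Euclidean motions and dilations, and it is an $\cO(N-1)$-equivariant field shaped like a spherical vortex. In the same dimensions we prove that the inequality is stable, with a constant of order $1/N$, and we show that its sharp constant equals the Sobolev constant times $1+(8+o(1))/N^2$. The symmetry of ground states in dimension three remains open.
\end{abstract}

\section{Introduction}

We study the curl-curl problem
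\begin{equation}\label{e-main}
\nabla\times\nabla\times\UU=|\UU|^{p-2}\UU\quad\text{in }\rn,\qquad p:=2^*=\frac{2N}{N-2},\quad N\ge3.
\end{equation}
As in Schino's thesis \cite{Schino}, the left-hand side means $\nabla(\nabla\cdot\UU)-\Delta\UU$. When $N=3$, equations of this type describe time-harmonic electric fields in nonlinear media with vanishing permittivity, as well as the magnetostatic fields in the model of Benci and Fortunato \cite{BenFor}. The operator annihilates all gradients, so the equation is not elliptic. Rearrangements and moving planes, which identify the ground states of the scalar critical equation, are not available.

Azzollini, Benci, D'Aprile, and Fortunato \cite{ABDF} avoided the kernel, for a noncritical nonlinearity in $\R^3$, by means of the ansatz
\begin{equation}\label{e-cyl}
\UU(x)=\frac{u(r,x_3,\dots,x_N)}{r}\,(-x_2,x_1,0,\dots,0),\qquad r=\sqrt{x_1^2+x_2^2}.
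\end{equation}
Such fields are divergence-free and reduce the problem to a scalar equation with the potential $1/r^2$. D'Aprile and Siciliano \cite{DApSic} then found solutions whose field lines lie in the planes through the axis. The ansatz \eqref{e-cyl} was applied to the critical problem by Gaczkowski, Mederski, and Schino \cite{Gacz} for $N=3$, and in \cite[Chapter 4]{Schino} for every $N\ge3$. In particular, \cite[Corollary 4.1.4]{Schino}, which relies on \cite{BGR}, gives a solution to \eqref{e-main} with least energy among those of the form \eqref{e-cyl}. Whether it has least energy among all solutions is left undecided there.

Without symmetry, ground states in $\R^3$ were obtained by Mederski, Schino, and Szulkin \cite{MeScSz} for noncritical nonlinearities and by Mederski and Szulkin \cite{MeSzu} for \eqref{e-main}. The latter paper identifies them with the optimizers of a Sobolev inequality for the curl and asks whether they are symmetric \cite[Section 7, (P3)]{MeSzu}. Optimizers of a related, conformally invariant inequality were found by Frank and Loss \cite{FrankLoss}.

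More recently, Liu, Wang, Wang, and Yang \cite{LWWY} studied the dependence of the three-dimensional constant on the domain and the structure of the solutions. Mederski \cite{Mederski} described symmetric extremals by means of the hyperbolic plane, leaving open their optimality among all fields. Wang and Zhang \cite{WangZhang} found the sharp constant in the helicity inequality, which involves a different functional. To our knowledge, the ground states to \eqref{e-main} have not been identified in any dimension.

Here we identify them in all sufficiently large dimensions, and we show that the ansatz \eqref{e-cyl} misses them in every dimension $N\ge5$. We do not settle the case $N=3$.

\section{Statement of the results}

We write $|\cdot|_s$ for the norm of $L^s(\rn)$, integrals without a domain are over $\rn$ unless stated otherwise, and $q:=2N/(N+2)$ is the exponent conjugate to $p$. Let $\cD:=\cD^{1,2}(\rn,\rn)$ and
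\[
\cV:=\{v\in\cD:\nabla\cdot v=0\},\qquad
\cW:=\overline{\{\nabla\varphi:\varphi\in\cC_c^\infty(\rn)\}}\subset L^p(\rn,\rn).
\]
Harmonic fields in $L^p$ vanish, so $\cV\cap\cW=\{0\}$. By a solution to \eqref{e-main} we mean a critical point $\UU=v+w\in\cV\oplus\cW$ of
\[
E(\UU):=\frac12|\nabla\times\UU|_2^2-\frac1p|\UU|_p^p=\frac12|\nabla v|_2^2-\frac1p|v+w|_p^p,
\]
where $|\nabla\times\UU|^2:=\sum_{i<l}(\partial_i\UU_l-\partial_l\UU_i)^2$. A \emph{ground state} minimizes $E$ among all nontrivial solutions.

For $v\in\cV$ let $w(v)$ be the unique minimizer of $|v+w|_p$ over $w\in\cW$, and set
\[
[v]:=|v+w(v)|_p,\qquad \Sc:=\inf_{v\in\cV\setminus\{0\}}\frac{|\nabla v|_2^2}{[v]^2}.
\]
A field that attains this infimum is an \emph{optimizer}, and $\cG$ is the set consisting of the optimizers and $0$. We denote by $S$ the Sobolev constant and by $W$ the positive multiple of $(1+|x|^2)^{-(N-2)/2}$ with $|W|_p=1$, so that $|\nabla W|_2^2=S$. Since $[v]\le|v|_p$ and $|\nabla|v||\le|\nabla v|$, we have $\Sc\ge S$.

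All these objects are invariant under the \emph{similarities}
\[
\UU\mapsto\lambda^{(N-2)/2}O^T\UU(\lambda O\cdot{}+x_0),\qquad\lambda>0,\ O\in\cO(N),\ x_0\in\rn.
\]
We call a field \emph{cylindrical} if a similarity brings it to the form \eqref{e-cyl}.

The first statement is due to Mederski and Szulkin \cite{MeSzu} when $N=3$. We include a proof for all dimensions.

\begin{Prop}\label{P:exist}
For every $N\ge3$, $\Sc$ is attained. The ground states to \eqref{e-main} are exactly the fields $v+w(v)$ with $v$ an optimizer and $[v]^{p-2}=\Sc$. Their energy is $\frac1N\Sc^{N/2}$.
\end{Prop}

Our main results are the following three theorems.

\begin{Th}\label{T:break}
(a) If $N\ge5$, then no ground state to \eqref{e-main} is cylindrical.

(b) If $N=4$, then some ground state to \eqref{e-main} is not cylindrical.
\end{Th}

Thus, for $N\ge5$, the solution from \cite[Corollary 4.1.4]{Schino} lies strictly above the ground state level.

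\begin{Th}\label{T:unique}
There exist $N_0\ge5$ and $\beta>0$ such that the following hold for every $N\ge N_0$.
\begin{itemize}
\item[(a)] The ground state to \eqref{e-main} is unique up to similarities.
\item[(b)] After a similarity, and writing $x=(x_1,x')\in\R\times\R^{N-1}$, it has the form
\begin{equation}\label{e-vortex}
\UU(x)=A(x_1,|x'|)\,e_1+B(x_1,|x'|)\,\frac{(0,x')}{|x'|},
\end{equation}
with $A$ even and $B$ odd in $x_1$.
\item[(c)] For every $v\in\cV$,
\[
|\nabla v|_2^2-\Sc[v]^2\ge\frac\beta N\inf_{\tilde v\in\cG}|\nabla(v-\tilde v)|_2^2.
\]
\end{itemize}
\end{Th}

The symmetry \eqref{e-vortex} is the higher-dimensional version of the one in \cite{DApSic}. The ground state is not given by an explicit formula, but we can describe it asymptotically.

\begin{Th}\label{T:asym}
As $N\to\infty$,
\[
\frac{\Sc}{S}=1+\frac{8+o(1)}{N^2},
\]
and a suitable optimizer $v$ satisfies $|\nabla(v-We_1)|_2^2=\frac{1+o(1)}{N}|\nabla W|_2^2$.
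\end{Th}

The starting point is that the divergence constraint is cheap in high dimensions: it raises the Sobolev constant by a relative amount $O(N^{-2})$ (Lemma \ref{L:upper}). This is of lower order than $1/N$, which is the relative spectral gap of the Sobolev functional at $W$. It is also of lower order than the cost of the vortex in \eqref{e-cyl}, which proves Theorem \ref{T:break} (a) for $N\ge11$. For $5\le N\le14$ we show instead that cylindrical solutions are unstable in a direction built from a special conformal vector field.

For Theorem \ref{T:unique}, the stability theorem of Dolbeault, Esteban, Figalli, Frank, and Loss \cite{DEFFL} places every almost optimizer near $We_1$. We then follow the scheme of Bianchi and Egnell \cite{BE}, but we expand around an unknown optimizer. This requires a coercivity estimate for the Hessian on a whole $L^p$-neighbourhood of $We_1$, with a radius independent of $N$ (Lemma \ref{L:coerc}). The nonlinear map $v\mapsto w(v)$ never has to be differentiated, since freezing $w$ gives an inequality in the right direction.

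\section{Functional setting}

Each $h\in\cD$ is the orthogonal sum of a field in $\cV$ and a gradient, and
\begin{equation}\label{e-divcurl}
|\nabla h|_2^2=|\nabla\times h|_2^2+|\nabla\cdot h|_2^2.
\end{equation}
For $j\in L^q(\rn,\rn)$ let $Kj\in\cD$ solve $-\Delta Kj=j$, and set
\[
Q(j):=\int j\cdot Kj=|\nabla Kj|_2^2.
\]
The annihilator of $\cW$ is $\cJ:=\{j\in L^q(\rn,\rn):\nabla\cdot j=0\}$, and $K\cJ\subset\cV$. Hence $w=w(v)$ if and only if $|v+w|^{p-2}(v+w)\in\cJ$, and
\[
[v]=\max\Bigl\{\int j\cdot v:\ j\in\cJ,\ |j|_q=1\Bigr\}.
\]
Exchanging the order of two suprema, we obtain
\begin{equation}\label{e-dual}
\frac1{\Sc}=\sup_{j\in\cJ\setminus\{0\}}\frac{Q(j)}{|j|_q^2}.
\end{equation}

A field $\UU=v+w$ solves \eqref{e-main} if and only if $j:=|\UU|^{p-2}\UU$ belongs to $\cJ$ and $v=Kj$. If it is a nontrivial solution, then $w=w(v)$ and
\begin{equation}\label{e-sol}
Q(j)=|\nabla v|_2^2=|\UU|_p^p=|j|_q^q,\qquad
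\frac{|j|_q^2}{Q(j)}=\frac{|\nabla v|_2^2}{[v]^2}=|\UU|_p^{p-2},\qquad
E(\UU)=\frac1N|\UU|_p^p.
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:exist}]
We combine the a.e.\ convergence argument of \cite{MeSzu} with Lieb's method \cite{Lieb}. Take $v_n\in\cV$ with $[v_n]=1$ and $|\nabla v_n|_2^2\to\Sc$. Put $\UU_n:=v_n+w(v_n)$ and $j_n:=|\UU_n|^{p-2}\UU_n\in\cJ$. Then $|j_n|_q=1=\int j_n\cdot v_n\le Q(j_n)^{1/2}|\nabla v_n|_2$, so $Q(j_n)\to1/\Sc$.

Since $|v_n|_p\ge1$, after translations and dilations and along a subsequence we have $v_n\rightharpoonup v\ne0$ in $\cD$, see \cite{Gerard}. We may also assume that $w(v_n)\rightharpoonup w$ in $\cW$ and that $|v_n-v|^p\,dx$ converges weakly to a measure $\nu$. This measure is concentrated on a countable set \cite[Lemma I.1]{Lions}. Set $\UU:=v+w\ne0$, $j:=|\UU|^{p-2}\UU$, and
\[
\gamma_n:=(j_n-j)\cdot(\UU_n-\UU)\ge0.
\]
On a ball $B$ we can write $w(v_n)-w=\nabla\varphi_n$ with $\varphi_n\to0$ in $L^p(B)$. For $\chi\in\cC_c^\infty(B)$ with $0\le\chi\le1$ we have $\int\chi j_n\cdot\nabla\varphi_n=-\int\varphi_nj_n\cdot\nabla\chi\to0$. Therefore
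\[
\limsup_n\int\chi\gamma_n=\limsup_n\int\chi j_n\cdot(v_n-v)\le\Bigl(\int\chi^p\,d\nu\Bigr)^{1/p}.
\]
As $\nu$ is singular, the right-hand side can be made arbitrarily small with $\chi=1$ outside an arbitrarily small part of $B$. Thus $\gamma_n\to0$ locally in measure. By strict monotonicity, $j_n\to j$ a.e.\ along a subsequence. In particular, $j_n\rightharpoonup j$ and $j\in\cJ$.

Let $t:=|j|_q^q\in\,]0,1]$. The Brezis--Lieb lemma \cite{BrezisLieb} gives $|j_n-j|_q^q\to1-t$, while $Q(j_n)=Q(j)+Q(j_n-j)+o(1)$. By \eqref{e-dual}, $1\le t^{2/q}+(1-t)^{2/q}$, so $t=1$. Hence $j_n\to j$ in $L^q$, $j$ attains \eqref{e-dual}, and $Kj$ is an optimizer.

Now let $v$ be any optimizer with $[v]^{p-2}=\Sc$, and put $\UU:=v+w(v)$, $j:=|\UU|^{p-2}\UU\in\cJ$. Then $|\nabla v|_2^2=\int j\cdot v=[v]^p$, and $Q(j)\le[v]^p$ by \eqref{e-dual}. So $|\nabla(Kj-v)|_2^2\le0$ and $\UU$ is a solution. The remaining claims follow from \eqref{e-sol}.
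\end{proof}

\begin{Lem}\label{L:upper}
If $N\ge5$, then
\[
\frac{\Sc}{S}\le1+\frac{8(N-1)}{N(N-2)(N-4)}.
\]
\end{Lem}

\begin{proof}
Let $y:=(1+|x|^2)^{-1}$ and $m_s:=\int y^s$. From $m_{s+1}/m_s=(s-N/2)/s$ we get
\[
m_{N-1}=\frac{2(N-1)}{N-2}m_N,\qquad m_{N-2}=\frac{4(N-1)}{N-4}m_N.
\]
Recall that $S=N(N-2)m_N^{2/N}$. Set $h:=y^{(N-2)/2}e_1/(N-2)$ and
\[
j:=\nabla(\nabla\cdot h)-\Delta h=y^{N/2}\bigl((Ny-1)e_1+Nyx_1x\bigr)\in\cJ.
\]
The field $Kj$ is the divergence-free part of $h$. By \eqref{e-divcurl},
\[
Q(j)=|\nabla h|_2^2-|\nabla\cdot h|_2^2=\frac{N-1}{N}(m_{N-1}-m_N)=\frac{N-1}{N-2}m_N.
\]
The mean of $|j|^2$ over a sphere centred at $0$ is $(N-1)y^N(Ny^2-2y+1)$. H\"older's inequality yields
\[
|j|_q^2\le m_N^{2/N}\int\frac{|j|^2}{y^2}=m_N^{2/N}(N-1)\Bigl(N+\frac{8(N-1)}{(N-2)(N-4)}\Bigr)m_N.
\]
The claim follows from \eqref{e-dual}.
\end{proof}

In the next sections we use the Hessian of $\frac1p|u|^p$, $u\in\rn$, namely
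\[
M(u):=|u|^{p-2}\Bigl(I_N+(p-2)\frac{u\otimes u}{|u|^2}\Bigr),\qquad M(0):=0.
\]

\section{Ground states and cylindrical symmetry}

A field $\UU\in\cV\oplus\cW$ of the form \eqref{e-cyl} is divergence-free in the sense of distributions, so it belongs to $\cV$. If it solves \eqref{e-main}, then $-\Delta\UU=|\UU|^{p-2}\UU$.

\begin{Lem}\label{L:lower}
If $\UU\in\cV$ is of the form \eqref{e-cyl}, then $|\nabla\UU|_2^2\ge2^{2/N}S|\UU|_p^2$.
\end{Lem}

\begin{proof}
The component $\UU_1$ is odd in $x_2$. The Sobolev inequality on each of the two half-spaces gives $|\nabla\UU_1|_2^2\ge2^{2/N}S|\UU_1|_p^2$. The same holds for $\UU_2$, and $|\UU|_p^2\le|\UU_1|_p^2+|\UU_2|_p^2$ by Minkowski's inequality.
\end{proof}

\begin{Lem}\label{L:unstable}
If $5\le N\le14$ and $\UU$ is a nontrivial solution to \eqref{e-main} of the form \eqref{e-cyl}, then $j:=|\UU|^{p-2}\UU$ does not attain the supremum in \eqref{e-dual}.
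\end{Lem}

\begin{proof}
By \cite{BrezisKato} and Schauder estimates, $\UU$ is of class $\cC^3$. So is its componentwise Kelvin transform, which solves the same system $-\Delta\UU=|\UU|^{p-2}\UU$ in $\cD$. Thus
\[
|\nabla^i\UU(x)|\le C(1+|x|)^{2-N-i},\qquad i=0,1,2.
\]
Since $N\ge5$, these bounds justify all the integrations by parts below. We write $M:=M(\UU)$ and $d:=N-4$, and we use repeatedly that $\UU$ and $j$ are divergence-free and orthogonal to $x$.

\emph{Step 1: an admissible direction.} Let $X:=2x_1x-|x|^2e_1$ and
\[
\xi:=(X\cdot\nabla)\UU+(N-2)x_1\UU\in\cD,\qquad \kappa:=d\,x_1j-2j_1x.
\]
From $\partial_iX_l=2(\delta_{i1}x_l+x_1\delta_{il}-x_i\delta_{l1})$ and $\Delta X=-2(N-2)e_1$ we obtain
\[
-\Delta\xi=(X\cdot\nabla)j+(N+2)x_1j=M\xi.
\]
Since $\sum_ix_i\partial_1\UU_i=-\UU_1$, and likewise for $j$, we also have
\begin{equation}\label{e-divs}
\nabla\cdot\xi=2x\cdot\nabla\UU_1+N\UU_1,\qquad
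\nabla\cdot(M\xi)=2x\cdot\nabla j_1+(N+4)j_1=-\nabla\cdot\kappa.
\end{equation}
Hence $k:=M\xi+\kappa\in\cJ$. Moreover,
\[
k=M(\xi+\tau),\qquad\text{where }\tau:=\frac{d}{p-1}x_1\UU-2\UU_1x.
\]

\emph{Step 2: the second variation.} The function $k\cdot\UU$ changes sign under $(x_1,x_2)\mapsto(-x_1,-x_2)$, so $\int k\cdot\UU=0$. Therefore $Q(j+tk)=Q(j)+t^2Q(k)$.

Where $\UU=0$ we have $k=0$. Elsewhere the Hessian of $\frac1q|\cdot|^q$ at $j$ is $M^{-1}$, and the concavity of $s\mapsto s^{q/2}$ gives
\[
0\le|j+tk|^q-|j|^q-qt\,\UU\cdot k\le\frac q2t^2|j|^{q-2}|k|^2\le Ct^2|\UU|^{p-2}|\xi+\tau|^2.
\]
The last function is integrable. By dominated convergence,
\[
|j+tk|_q^q=|j|_q^q+\frac q2t^2\int k\cdot(\xi+\tau)+o(t^2).
\]
Since $Q(j)=|j|_q^q$, it suffices to prove that
\[
\Theta:=Q(k)-\int k\cdot(\xi+\tau)>0.
\]
We have $Kk=\xi+K\kappa$ and $M\tau=\kappa$. The terms containing $\xi$ cancel, and
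\begin{equation}\label{e-Theta}
\Theta=Q(\kappa)-\int\kappa\cdot\tau=Q(\kappa)-\frac{d^2}{p-1}I_1-4I_2,
\end{equation}
where we set
\[
I_0:=\int\UU_1^2=\frac12\int|\UU|^2,\qquad I_1:=\int x_1^2|\UU|^p,\qquad I_2:=\int|x|^2j_1\UU_1.
\]

\emph{Step 3: a lower bound for $Q(\kappa)$.} For $c\in\R$ let $z:=c\,x_1\UU-2\UU_1x\in\cD$. Then $\int\kappa\cdot z=cdI_1+4I_2$. From
\[
-\Delta(x_1\UU)=x_1j-2\partial_1\UU,\qquad-\Delta(\UU_1x)=j_1x-2\nabla\UU_1
\]
we get
\[
\int|\nabla(x_1\UU)|^2=I_1+2I_0,\qquad
\int|\nabla(\UU_1x)|^2=I_2+NI_0,\qquad
\int\nabla(x_1\UU)\cdot\nabla(\UU_1x)=2I_0.
\]
As $Kk$ is divergence-free, $\nabla\cdot K\kappa=-\nabla\cdot\xi$. So \eqref{e-divs} gives $\nabla\cdot(z-K\kappa)=(c-N)\UU_1$. By \eqref{e-divcurl},
\[\begin{split}
Q(\kappa)&=2\int\kappa\cdot z-|\nabla z|_2^2+|\nabla(z-K\kappa)|_2^2\\
&\ge2cdI_1+8I_2-c^2(I_1+2I_0)-4(I_2+NI_0)+8cI_0+(c-N)^2I_0.
\end{split}\]
Inserting this in \eqref{e-Theta}, the terms with $I_2$ cancel and
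\[
\Theta\ge\Bigl(2cd-c^2-\frac{N-2}{N+2}d^2\Bigr)I_1+(Nd-2cd-c^2)I_0.
\]
The choice $c=d/2$ yields
\[
\Theta\ge\frac{14-N}{4(N+2)}\,d^2I_1+\frac{20-N}{4}\,d\,I_0>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:break}]
\textit{(a)} Suppose that $\UU$ is a ground state of the form \eqref{e-cyl}. By Proposition \ref{P:exist} and \eqref{e-sol}, $|\UU|^{p-2}\UU$ attains \eqref{e-dual} and $|\nabla\UU|_2^2=\Sc|\UU|_p^2$. For $5\le N\le14$ this contradicts Lemma \ref{L:unstable}. For $N\ge11$ we have
\[
\frac{8(N-1)}{(N-2)(N-4)}\le\frac{80}{63}<2\ln2.
\]
So Lemma \ref{L:upper} gives $\Sc<2^{2/N}S$, which contradicts Lemma \ref{L:lower}.

\textit{(b)} Let $N=4$ and let $\iota$ be the inversion in the unit sphere centred at $e_1$. The pull-back $\iota^*\UU:=(D\iota)^T\,\UU\circ\iota$ preserves $|\nabla\times\UU|_2$ and $|\UU|_4$. Smooth fields with compact support in $\R^4\setminus\{e_1\}$ are dense in $\cV\oplus\cW$, so $\iota^*$ is an automorphism of this space that preserves $E$. Hence it maps ground states to ground states.

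If $\UU$ is a ground state of the form \eqref{e-cyl}, then $\iota^*\UU$ is divergence-free away from $e_1$ if and only if $|x-e_1|^{-4}\UU$ is. The divergence of the latter field is $4|x-e_1|^{-6}\UU_1\not\equiv0$. Thus $\iota^*\UU$ is not cylindrical.
\end{proof}

\section{Estimates independent of the dimension}

In this section and the next, $N\ge6$ and
\[
\theta:=p-2=\frac4{N-2}\le1.
\]
We pass to $\mbS^N$ by the stereographic map $\omega=(\omega',\omega_0)=(2yx,2y-1)$, where $y=(1+|x|^2)^{-1}$. It carries $W^p\,dx$ to the uniform probability measure $\sigma$. A field $v$ on $\rn$ is \emph{represented} by the map $a:=v/W\colon\mbS^N\to\rn$. We write $\|\cdot\|_s$ for the norm of $L^s(\sigma)$ and set
\[
D(a):=\frac1N\int_{\mbS^N}|\nabla a|^2\,d\sigma,\qquad\|a\|^2:=\|a\|_2^2+\theta D(a).
\]
Then $|v|_p=\|a\|_p$ and $|\nabla v|_2^2=S\|a\|^2$, and the Sobolev inequality reads $\|a\|_p\le\|a\|$. On spherical harmonics of degree $\ell$ we have $D(a)=\frac{\ell(N+\ell-1)}{N}\|a\|_2^2$. This factor is $0$ for $\ell=0$, $1$ for $\ell=1$, and larger than $2$ for $\ell\ge2$.

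Let $P$ be the orthogonal projection onto the span of the constant vectors and of $\omega_ie_1$, $0\le i\le N$. Let $P_2$ be the orthogonal projection onto the spherical harmonics of degree two with values in $e_1^\perp$. It does not matter whether orthogonality refers to $\|\cdot\|$ or to $\|\cdot\|_2$.

The splitting by height in the next two proofs is modelled on the one in \cite{DEFFL}.

\begin{Lem}\label{L:coerc}
For every $\eta\in\,]0,1[$ there exist $\eps>0$ and $N_1$ with the following property. If $N\ge N_1$, $\|u-e_1\|_p\le\eps$, and $h\in H^1(\mbS^N,\rn)$ satisfies $Ph=0$, then
\[
\|h\|^2-\int_{\mbS^N}h\cdot M(u)h\,d\sigma\ge(1-\eta)\theta\bigl(\|h\|^2+\|P_2h\|_2^2\bigr).
\]
\end{Lem}

\begin{proof}
All integrals are with respect to $\sigma$. Normalize $\|h\|=1$ and put
\[
L:=48/\eta,\qquad T:=2e^{1+2L}.
\]
We take $\eps:=\eta/(36T)$ and $N_1$ so large that $\theta\le1/(2L)$. Split $h=b+g$ with $b:=\min\{1,T/|h|\}\,h$. Writing $h=|h|n$ with $|n|=1$, we see that $D(h)\ge D(b)+D(g)$ and $\|b\|^2+\|g\|^2\le1$.

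\emph{The large part.} The function $g$ vanishes outside $\Omega:=\{|h|>T\}$, and $\sigma(\Omega)^{1/p}\le1/T$. Hence $\|u\|_{L^p(\Omega)}\le2/T$. By the H\"older and Sobolev inequalities,
\begin{equation}\label{e-large}
\int g\cdot M(u)g\le(1+\theta)(2/T)^\theta\|g\|^2\le e^{-2L\theta}\|g\|^2\le(1-L\theta)\|g\|^2.
\end{equation}

\emph{The remaining potential terms.} Let $s:=|u-e_1|$. Then $|u|^\theta\le1+\theta s$ and, if $u\ne0$, $\bigl|u/|u|-e_1\bigr|\le2s$. Therefore
\[
n\cdot(M(u)-I_N)n\le\theta\bigl((n\cdot e_1)^2+6s\bigr).
\]
We multiply this by $|h|^2-|g|^2$, which lies between $0$ and $\min\{|h|^2,2T|h|\}$, and integrate:
\[
\int h\cdot(M(u)-I_N)h\le\int g\cdot(M(u)-I_N)g+\theta\|h\cdot e_1\|_2^2+12\theta T\eps.
\]
Together with \eqref{e-large}, this gives
\begin{equation}\label{e-split}
\frac1\theta\Bigl(\|h\|^2-\int h\cdot M(u)h\Bigr)\ge D(b)-\|h\cdot e_1\|_2^2+L\|g\|^2-12T\eps.
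\end{equation}

\emph{The bounded part.} Expanding in spherical harmonics,
\[
D(b)\ge\|b\|_2^2+\|b\cdot e_1\|_2^2+\|P_2b\|_2^2-2\|Pb\|_2^2.
\]
The right-hand side is at most $3$. Writing $D(b)=\theta D(b)+(1-\theta)D(b)$, we obtain
\[
D(b)\ge\|b\|^2+\|b\cdot e_1\|_2^2+\|P_2b\|_2^2-2\|Pb\|_2^2-3\theta.
\]
Each of the first three terms is at least the corresponding term for $h$ minus $2\|g\|$. Also $\|Pb\|_2^2=\|Pg\|_2^2\le\|g\|$. Hence the right-hand side of \eqref{e-split} is at least
\[
1+\|P_2h\|_2^2-8\|g\|+L\|g\|^2-3\theta-12T\eps\ge1+\|P_2h\|_2^2-\frac{16}L-3\theta-12T\eps.
\]
Each of the last three terms has size at most $\eta/3$, and the lemma follows.
\end{proof}

We shall use the following form of \cite[Theorem 1.1]{DEFFL}. There is $\beta_0>0$ such that, for all $N\ge3$ and all real-valued $f\in\cD^{1,2}(\rn)$,
\begin{equation}\label{e-DEFFL}
|\nabla f|_2^2-S|f|_p^2\ge\frac{\beta_0}N\inf_{c\in\R,\ \lambda>0,\ x_0\in\rn}|\nabla(f-cW_{\lambda,x_0})|_2^2,
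\end{equation}
where $W_{\lambda,x_0}:=\lambda^{(N-2)/2}W(\lambda(\cdot-x_0))$. We say that $v\in\cD$ is \emph{centred} if its representative $a$ satisfies $Pa=e_1$.

\begin{Lem}\label{L:close}
For every $\eps>0$ there exist $\delta\in\,]0,1]$ and $N_2$ with the following property. Let $N\ge N_2$, $v\in\cD\setminus\{0\}$, and
\[
|\nabla v|_2^2\le(1+\delta/N)S|v|_p^2.
\]
Then, after a similarity and multiplication by a positive number, $v$ is centred and $\|a-e_1\|\le\eps$.
\end{Lem}

\begin{proof}
It suffices to consider a sequence of fields with $N\to\infty$, $\|a\|_p=1$, and $\|a\|^2=1+o(\theta)$. Write $a=fn$ with $f:=|a|$. Since $|\nabla a|^2=|\nabla f|^2+f^2|\nabla n|^2$ and $\|f\|\ge1$, we have
\begin{equation}\label{e-direction}
\|f\|^2=1+o(\theta),\qquad\frac1N\int_{\{f>0\}}f^2|\nabla n|^2\,d\sigma=o(1).
\end{equation}
By \eqref{e-DEFFL}, after a translation and a dilation, $f$ is at distance $o(1)$ from a constant in the norm $\|\cdot\|$. As $f\ge0$ and $\|f\|_p=1$, it follows that $\|f-1\|_2\to0$.

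Let $f_1:=\min\{f,2\}$ and $f_2:=f-f_1$. We claim that $D(f_1)\to0$. We have
\[
\theta D(f_1)=\|f\|^2-\|f_2\|^2-\int(f^2-f_2^2)\,d\sigma,\qquad
\|f_2\|^2\ge\|f_2\|_p^2\ge\int f_2^p\,d\sigma.
\]
With $\Phi(t):=(t^p-t^2)/\theta$, this and \eqref{e-direction} give
\[
D(f_1)\le\int\bigl(\Phi(f)-\Phi(f_2)\bigr)\,d\sigma+o(1).
\]
Recall that $(t^\theta-1)/\theta\le t-1$. Where $f\le2$, the integrand is thus at most $4|f-1|$. Where $f>2$, we have
\[
\Phi'(t)=t^{p-1}+2t\,\frac{t^\theta-1}\theta\le3f^2\qquad\text{for }t\in[0,f],
\]
so the integrand is at most $6f^2\le24(f-1)^2$. The claim follows.

By the claim and \eqref{e-direction}, $b:=f_1n$ satisfies $D(b)\to0$. If $\bar b\in\rn$ is its mean, then $\|b-\bar b\|_2^2\le D(b)\to0$. Moreover, $\|a-b\|_2\le\|f-1\|_2\to0$ and $\theta D(a)=\|a\|^2-\|f\|_2^2\to0$. Hence $\|a-\bar b\|\to0$.

Consequently, the distance in $\cD$ from $v$ to the set $\{W_{\lambda,x_0}c:c\in\rn,\ \lambda>0,\ x_0\in\rn\}$ is $o(|\nabla v|_2)$. This distance is attained, because $W_{\lambda,x_0}\rightharpoonup0$ when $(\lambda,x_0)$ leaves every compact subset of $]0,\infty[\,\times\rn$. After a similarity and a multiplication, a nearest point is $We_1$. Differentiating in $c$, $\lambda$, and $x_0$ shows that $a-e_1$ is orthogonal to the constant vectors and to each $\omega_ie_1$. Thus $Pa=e_1$ and $\|a-e_1\|\to0$.
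\end{proof}

\section{Proof of Theorems \ref{T:unique} and \ref{T:asym}}

Throughout this section, $N$ is large and $o(1)$ refers to $N\to\infty$. By Lemma \ref{L:upper},
\[
\Lambda:=\Sc/S=1+O(N^{-2}).
\]
An optimizer $v_*$ satisfies $|\nabla v_*|_2^2\le\Lambda S|v_*|_p^2$. By Lemma \ref{L:close}, we can choose it to be centred, with representative
\begin{equation}\label{e-star}
a_*=e_1+R,\qquad PR=0,\qquad\|R\|=o(1).
\end{equation}
Let $u_*$ represent $\UU_*:=v_*+w(v_*)$, and put $\mu:=[v_*]=\|u_*\|_p$. Then $\Lambda\mu^2=\|a_*\|^2$, so $\mu$ and $\|a_*\|_p$ tend to $1$. The minimality of $w(v_*)$ gives $\|(a_*+u_*)/2\|_p\ge\mu$. Clarkson's inequality then yields
\[
\Bigl\|\frac{a_*-u_*}2\Bigr\|_p^p\le\frac12\bigl(\|a_*\|_p^p-\mu^p\bigr)=o(1),
\qquad\text{whence}\qquad\|u_*-e_1\|_p=o(1).
\]
By Proposition \ref{P:exist} and homogeneity, $-\Delta v_*=\Sc\mu^{-\theta}|\UU_*|^\theta\UU_*$. If $(\cdot|\cdot)$ is the scalar product associated with $\|\cdot\|$, this means that
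\begin{equation}\label{e-EL}
(a_*|h)=\Lambda\mu^{-\theta}\int|u_*|^\theta u_*\cdot h\,d\sigma\qquad\text{for all }h\in H^1(\mbS^N,\rn).
\end{equation}

Finally, Taylor's formula for $|\cdot|^p$ and the concavity of $s\mapsto s^{2/p}$ give, for $u\ne0$ and $h$ in $L^p(\sigma)$,
\begin{equation}\label{e-Taylor}
\|u+h\|_p^2\le\|u\|_p^2+2\|u\|_p^{-\theta}\Bigl(\int|u|^\theta u\cdot h\,d\sigma+\int_0^1(1-t)\int h\cdot M(u+th)h\,d\sigma\,dt\Bigr).
\end{equation}

Let $\eps_0$ be the number given by Lemma \ref{L:coerc} for $\eta=1/2$.

\begin{Lem}\label{L:local}
If $N$ is sufficiently large, $v\in\cV$ is centred, and its representative satisfies $\|a-e_1\|\le\eps_0/4$, then
\[
|\nabla v|_2^2-\Sc[v]^2\ge\frac1N|\nabla(v-v_*)|_2^2.
\]
\end{Lem}

\begin{proof}
Put $h:=a-a_*$. Then $Ph=0$ and, for large $N$, $\|u_*+th-e_1\|_p\le\eps_0$ for all $t\in[0,1]$. We also have
\[
[v]\le|v+w(v_*)|_p=\|u_*+h\|_p.
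\]
By \eqref{e-Taylor}, \eqref{e-EL}, and Lemma \ref{L:coerc},
\[
\Lambda[v]^2\le\|a_*\|^2+2(a_*|h)+\Lambda\mu^{-\theta}\Bigl(1-\frac\theta2\Bigr)\|h\|^2.
\]
Since $\mu\to1$ and $\Lambda=1+O(N^{-2})$, we have $\Lambda\mu^{-\theta}=1+o(\theta)$. Therefore, for large $N$,
\[
\|a\|^2-\Lambda[v]^2\ge\frac\theta4\|h\|^2\ge\frac1N\|h\|^2.
\]
Multiplying by $S$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:unique}]
Let $\delta$ be given by Lemma \ref{L:close} for $\eps=\eps_0/4$, and set $\beta:=\delta/4$.

\textit{(c)} If $\Sc[v]^2\le(1-\beta/N)|\nabla v|_2^2$, then the inequality holds because $0\in\cG$. Otherwise, for large $N$,
\[
|\nabla v|_2^2\le\frac{\Lambda}{1-\beta/N}\,S|v|_p^2\le\Bigl(1+\frac\delta N\Bigr)S|v|_p^2.
\]
The inequality to be proved is homogeneous and invariant under similarities, so it follows from Lemmas \ref{L:close} and \ref{L:local}.

\textit{(a)} and \textit{(b)} The same two lemmas show that every optimizer coincides with $v_*$ after a similarity and multiplication by a positive number. In view of Proposition \ref{P:exist}, this proves \textit{(a)}.

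Now let $O\in\cO(N)$ satisfy $Oe_1=\pm e_1$, and consider the optimizer $\tilde v:=\pm O^Tv_*(O\,\cdot)$, with the same sign. The induced transformation of representatives is an isometry that fixes $e_1$ and preserves the range of $P$. Hence $\tilde v$ is centred, and its representative is at distance $\|R\|$ from $e_1$. Lemma \ref{L:local} gives $\tilde v=v_*$. As $w(v_*)$ is unique, it follows that
\[
\UU_*(Ox)=\pm O\UU_*(x)\qquad\text{whenever }Oe_1=\pm e_1.
\]
The matrices that fix $e_1$ yield the form \eqref{e-vortex}. The reflection $x_1\mapsto-x_1$ yields the parity of $A$ and $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:asym}]
We apply \eqref{e-Taylor} with $u=e_1$ and $h=R$. By \eqref{e-star}, the linear term vanishes, $\|a_*\|^2=1+\|R\|^2$, and Lemma \ref{L:coerc} can be used with any fixed $\eta$ once $N$ is large. Since $\|a_*\|_p\ge\mu$, we obtain
\begin{equation}\label{e-two}
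(1-o(1))\,\theta\bigl(\|R\|^2+\|P_2R\|_2^2\bigr)\le\|a_*\|^2-\|a_*\|_p^2\le(\Lambda-1)\mu^2.
\end{equation}

Next we test the condition $\nabla\cdot v_*=0$ with $\psi:=x_1y^{N/2+2}$. The function $W^{p-1}$ is a multiple of $y^{N/2+1}$, and
\[
4y^{-N/2-1}\nabla\psi=2(1+\omega_0)e_1-(N+4)\omega_1\omega'.
\]
So $a_*$ is orthogonal to this field in $L^2(\sigma)$. Using $PR=0$ and $\int\omega_1^2\,d\sigma=1/(N+1)$, we get
\[
(N+4)\int R\cdot\omega_1\omega'\,d\sigma=2-\frac{N+4}{N+1}=1-o(1).
\]
Write $\omega_1\omega'=\omega_1^2e_1+\zeta$. Then $P_2\zeta=\zeta$, $\|\zeta\|_2\le N^{-1/2}$, and $\|\omega_1^2\|_2\le\sqrt3/N$. Because $\|R\|=o(1)$, it follows that
\[
\|R\|^2\ge\|P_2R\|_2^2\ge\frac{1-o(1)}N.
\]
By \eqref{e-two}, $\Lambda-1\ge(8-o(1))/N^2$, and Lemma \ref{L:upper} gives the opposite bound. Inserting that bound in \eqref{e-two}, we conclude that $\|R\|^2=(1+o(1))/N$.
\end{proof}

\begin{Rem}
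By Theorem \ref{T:asym}, the ground state level is $1+(4+o(1))/N$ times the level $\frac1NS^{N/2}$ of the scalar critical equation. By Lemma \ref{L:lower}, every nontrivial cylindrical solution has at least twice the scalar energy. In large dimensions the ansatz \eqref{e-cyl} therefore overestimates the least energy by a factor of at least $2-o(1)$.
\end{Rem}

\begin{Rem}
We have not computed $N_0$, and the proof does not give a small value. We do not know whether Theorem \ref{T:unique} holds for all $N\ge5$. The instability in Lemma \ref{L:unstable} comes from a term proportional to $N-4$, which changes sign at the conformally invariant dimension. Our results thus give no evidence against the cylindrical symmetry of ground states in $\R^3$, but they show that a proof of it would have to use the dimension.
\end{Rem}

\end{document}
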